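\documentclass[11pt,reqno]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\pt}{\partial_t}
\newcommand{\px}{\partial_x}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\jt}{\langle t\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\cX}{\mathcal X}
\newcommand{\cT}{\mathcal T}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cQ}{\mathcal Q}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator*{\Res}{Res}

\begin{document}

\title[Kinks with a threshold resonance]{Asymptotic stability in the energy space of kinks\\ with a threshold resonance and sine-Gordon vacua}
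\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider scalar field equations on the line whose potential has the sine-Gordon form in arbitrarily small neighborhoods of the two vacua. Under a Fermi golden rule condition, we prove that the kink is asymptotically stable under all small perturbations in the energy space. No symmetry is assumed, and the linearized operator may have internal modes and a threshold resonance. The vacua are focusing and carry arbitrarily small breathers. The theorem applies to $C^2$-small modifications of the $\phi^4$ potential that keep both its internal mode and its resonance, but not to the $\phi^4$ potential itself. At the threshold, our condition requires the failure of the non-resonance property that L\"uhrmann and Schlag exploited for the sine-Gordon kink. The main step shows that long-time limits of the solution are reflectionless on each side of the kink.
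\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Scalar field models with sine-Gordon vacua}

We study real-valued solutions of
\begin{equation}\label{eq:main}
(\pt^2-\px^2)\phi=-W'(\phi),\qquad (t,x)\in\R\times\R .
\end{equation}
The potential $W$ is smooth, vanishes at two vacua $\zeta_-<\zeta_+$, and is positive between them. Both vacua have unit mass, that is, $W'(\zeta_\pm)=0$ and $W''(\zeta_\pm)=1$. The conserved energy has density
\[
e=\tfrac12(\pt\phi)^2+\tfrac12(\px\phi)^2+W(\phi).
\]
The kink $K$ is an increasing solution of $K'=\sqrt{2W(K)}$ joining $\zeta_-$ to $\zeta_+$. Boosts and translations produce the moving kinks
\[
K_{c,a}(t,x)=K\Bigl(\frac{x-ct-a}{\sqrt{1-c^2}}\Bigr),\qquad |c|<1,\quad a\in\R .
\]
The linearized operator $L=-\px^2+W''(K)$ has essential spectrum $[1,\infty)$ and ground state $K'$. Its finitely many eigenvalues in $(0,1)$ are called internal modes. A nonzero bounded solution of $Lf=f$ is called a threshold resonance.

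The two best known kinks both have a threshold resonance. For the sine-Gordon model, $W=1-\cos\phi$, a small breather can sit on the kink forever. These wobbling kinks \cite{Seg} rule out asymptotic stability in the energy space. For the $\phi^4$ model, $W=\frac18(1-\phi^2)^2$, asymptotic stability is expected, but it is known only under a symmetry that removes the resonance. This raises the question whether a resonance by itself prevents asymptotic stability in the energy space, and if not, what distinguishes the sine-Gordon kink.

We address this question for potentials that satisfy the following hypothesis.
\begin{itemize}
\item[(H1)] There are $b_\pm>0$ such that $W(\zeta_\pm+u)=b_\pm^{-2}\bigl(1-\cos(b_\pm u)\bigr)$ for all sufficiently small $|u|$.
\end{itemize}
This places no restriction on $W$ away from the vacua, and \eqref{eq:main} is not assumed to be integrable. The vacua are focusing, as in the $\phi^4$ model, and \eqref{eq:main} has breathers of arbitrarily small energy. Thus small waves need not disperse, and a stability proof must show that no breather can remain attached to the kink.

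\subsection{Previous results}

Orbital stability of kinks goes back to Henry--Perez--Wreszinski \cite{HPW}. Kowalczyk--Martel--Mu\~noz \cite{KMM} proved asymptotic stability of the $\phi^4$ kink under odd perturbations in the energy space. Their theorem was extended, still for odd perturbations, by Kowalczyk--Martel \cite{KM1} and Cuccagna--Maeda \cite{CM}. Without symmetry, Kowalczyk--Martel--Mu\~noz--Van Den Bosch \cite{KMMV} gave a sufficient condition that excludes internal modes and resonances. Chen--Li--Yang \cite{CLY} recently allowed one internal mode, and they report independent work of Kowalczyk and Martel that allows several. The theorem of \cite{CLY} is the closest to ours. It assumes a repulsivity condition that excludes resonances, and it applies to perturbations of the $\phi^4$ potential that destroy the resonance.

Results in which the resonance is active mostly concern localized data. The sine-Gordon kink was studied by integrable methods in \cite{AMP,CLL,KY}. L\"uhrmann--Schlag \cite{LS} gave a perturbative proof of its asymptotic stability under odd perturbations in a weighted space, and Chen--L\"uhrmann \cite{CL} removed the symmetry. These two proofs use a non-resonance property noticed in \cite{LLSS}: for the sine-Gordon resonance $f=\tanh$,
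\begin{equation}\label{eq:nonres}
\int_\R W'''(K)f^2g\ud x=0\qquad\text{whenever } Lg=4g .
\end{equation}
Failure of \eqref{eq:nonres} causes a logarithmic loss of decay in the model problem of \cite{LLSS}. It is also the main obstacle for the soliton of the focusing cubic Klein--Gordon equation, which is controlled for exponentially long times in \cite{LS2,PP}. For dispersive estimates near the $\phi^4$ kink on long finite time intervals, see Delort--Masmoudi \cite{DM}.

\subsection{Main results}

We make two further hypotheses.
\begin{itemize}
\item[(H2)] Every internal mode $\nu^2$ satisfies $\nu>\frac12$.
\item[(H3)] Let $f\ne0$ be either an eigenfunction of $L$ for an internal mode $\nu^2$, or a complex-valued solution of $Lf=f$, in which case we put $\nu=1$. Then there is a solution $g$ of $Lg=4\nu^2g$ with
\[
\int_\R W'''(K)f^2g\ud x\ne0 .
\]
\end{itemize}
The integral converges because (H1) gives $W'''(K)=O(e^{-|x|})$. For internal modes, (H3) is the usual Fermi golden rule \cite{Sig,SW}. At the threshold it says that two quadratic forms on a two-dimensional space have no common zero, which is the non-vanishing of one resultant. It involves the linearly growing solutions of $Lf=f$ as well as the bounded ones.

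\begin{theorem}\label{thm:main}
Assume \textup{(H1)--(H3)}. There exists $\delta_0>0$ with the following property. If
\[
\delta:=\|(u_0,u_1)\|_{H^1\times L^2}\le\delta_0,
\]
then the solution of \eqref{eq:main} with data $(K+u_0,u_1)$ is global. Moreover, there exist $v\in(-1,1)$ and $y\in C^1(\R)$ such that $y'(t)\to v$ as $t\to\infty$ and, for every $R>0$,
\[
\lim_{t\to\infty}\bigl\|(\phi,\pt\phi)(t,y(t)+\cdot)-(K_{v,0},\pt K_{v,0})(0,\cdot)\bigr\|_{(H^1\times L^2)(-R,R)}=0 .
\]
\end{theorem}

To our knowledge, earlier theorems that cover a full neighborhood of a kink in the energy space all exclude threshold resonances. The next result shows that our hypotheses are compatible with the spectral picture of the $\phi^4$ kink.

\begin{theorem}\label{thm:example}
For every $\eps>0$ there is an even potential $W$ with vacua $\pm1$ that satisfies \textup{(H1)--(H3)} and has the following properties. The difference $W-\frac18(1-\phi^2)^2$ is supported within distance $\eps$ of $\pm1$ and has $C^2$ norm less than $\eps$. The operator $L$ has exactly one internal mode, and it has an even threshold resonance.
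\end{theorem}

\begin{remark}
The sine-Gordon potential satisfies (H1) and (H2), and the conclusion of Theorem~\ref{thm:main} is false for it. So (H3) cannot be dropped. The identity \eqref{eq:nonres}, which helps to prove decay for localized data, violates (H3). In the energy space it is the emission of the second harmonic that stabilizes the kink.
\end{remark}

\begin{remark}
We do not prove asymptotic stability of the $\phi^4$ kink itself. Hypothesis (H1) is used to show that slow structures far from the kink do not keep exchanging radiation with it. For a non-integrable focusing vacuum, this appears to require an understanding of exponentially small effects for breathers with many bumps; see \cite{GGSZ,KM2} for related results. We also obtain no rate of convergence.
\end{remark}

\subsection{Proof ideas and overview}

We follow the compactness and rigidity scheme of Martel--Merle \cite{MM}. A \emph{limit solution} is a limit of late translates of $\phi$ centered at the kink. In Section~\ref{sec:setup} we show that these limits are strong and that the kink has an asymptotic velocity. Both facts come from a maximum principle for the Airy potential of the stress-energy tensor. For positive tensors this potential is convex, a structure studied by Serre \cite{Ser}. Here it is convex up to a sublinear error.

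On each side of the kink, $\phi$ solves the sine-Gordon equation, with boundary data about which we know almost nothing. In Section~\ref{sec:refl} we prove that limit solutions are nevertheless reflectionless there. More precisely, the Lax connection has a parallel projection that continues holomorphically across the real spectral axis, away from the thresholds. The statement is modeled on Remling's theorem on right limits of Jacobi matrices \cite{Rem}. Our transfer matrices are unitary and there is no Herglotz structure, so we argue with bounded analytic functions instead.

In Section~\ref{sec:rigid} we suppose that a limit solution is at local distance $A>0$ from the family of kinks, and we expand in $A$. At first order, the reflectionless property leaves only internal modes and threshold solutions. At second order, it forbids waves at twice their frequency on either side of the kink. Hypothesis (H3) says that the kink produces such a wave, which is a contradiction. No relation between $A$ and $\delta$ is needed. This matters, because a distant breather may be much larger than its tail at the kink. Section~\ref{sec:proofs} concludes the proofs.

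\section{Preliminaries}

\subsection{Notation and conventions}

We write $X\lesssim Y$ if $X\le CY$ with a constant that may depend on $W$, and $\jt=(1+t^2)^{1/2}$. The Pauli matrices are $\sigma_1,\sigma_2,\sigma_3$. For a $2\times2$ matrix $H$, we denote by $\|H\|$ the operator norm, by $|H|$ the Hilbert--Schmidt norm, and by $\adj H$ the adjugate.

Solutions satisfy $\phi-K\in C(\R;H^1)\cap C^1(\R;L^2)$. Integration along null lines gives
\begin{equation}\label{eq:null}
(\pt\mp\px)\phi(t,x)=(\pt\mp\px)\phi(0,x\mp t)-\int_0^tW'\bigl(\phi(s,x\mp(t-s))\bigr)\ud s .
\end{equation}
In particular, first derivatives have $L^2_{\rm loc}$ traces on timelike lines. The identities below extend from smooth solutions by approximation.

We also use the \emph{sideways energy estimate}. If $\px^2w-\pt^2w=Vw$ with $V$ bounded, then the $H^1\times L^2$ norm of $(w,\px w)(\cdot,x)$ on a time interval is at most $Ce^{C|x-x_0|}$ times the same norm at $x_0$, taken on the interval enlarged by $|x-x_0|$ at both ends.

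\subsection{Facts from function theory}

\begin{itemize}
\item[(F1)] If $g\ge0$ is superharmonic on a disc $4D\subset\C$, then the mean of $g^3$ over the concentric disc $D$ is at most $C(\inf_Dg)^3$. This is the weak Harnack inequality \cite[Theorem~8.18]{GT}.
\item[(F2)] Let $U\subset\C$ be open and let $F\colon U\to[0,\infty]$ be upper semicontinuous with $\int_U(\log^+F)^2<\infty$. Then the subharmonic functions on $U$ that are majorized by $F$ are uniformly bounded above on compact subsets of $U$ \cite{Dom}.
\item[(F3)] If a bounded sequence in $H^\infty$ of the unit disc converges pointwise, then its boundary values converge weak-$*$. Finitely many functions in $H^\infty$, not all zero, have a greatest common inner divisor. If $f$ is meromorphic and $fh_j\in H^\infty$ for functions $h_j\in H^\infty$ without common inner divisor, then $f$ belongs to the Smirnov class. Hence $f$ is holomorphic, and $\log|f|$ is majorized by the Poisson integral of its boundary values. See \cite[Chapter~II]{Gar}.
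\end{itemize}
We use (F3) on half-discs of the Riemann sphere, by conformal mapping.

\section{Setting up the analysis}\label{sec:setup}

\subsection{Limit solutions}

By orbital stability \cite{HPW,KMMV}, for small $\delta$ the solution is global and stays within $C\delta$ of the translates of $(K,0)$ in $H^1\times L^2$. The implicit function theorem then gives $y\in C^1(\R)$ with
\begin{gather}
\int_\R\bigl(\phi(t,y(t)+x)-K(x)\bigr)K'(x)\ud x=0,\label{eq:orth}\\
\|(\phi,\pt\phi)(t,y(t)+\cdot)-(K,0)\|_{H^1\times L^2}+|y'(t)|\lesssim\delta .\label{eq:orbital}
\end{gather}
Let $t_n\to\infty$. Along a subsequence, $\phi_n(t,x)=\phi(t_n+t,y(t_n)+x)$ converges locally uniformly to a solution $\psi$. The first derivatives converge weakly in $L^2$ at each time, and $y(t_n+t)-y(t_n)$ converges locally uniformly to a Lipschitz function $y_\psi(t)$. We call $\psi$ a \emph{limit solution}. The pair $(\psi,y_\psi)$ again satisfies \eqref{eq:orth} and \eqref{eq:orbital}.

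\subsection{Asymptotic velocity and strong convergence}

\begin{proposition}\label{prop:velocity}
The limit $v=\lim_{t\to\infty}y(t)/t$ exists. For every limit solution, $(\phi_n,\pt\phi_n)(0)$ converges strongly in $H^1_{\rm loc}\times L^2_{\rm loc}$. If a limit solution is a moving kink, then its velocity is $v$.
\end{proposition}

By local conservation of energy and momentum, there is a Lipschitz function $\Phi$ on $\R^2$ with $\Phi(0,0)=0$ and
\[
\px^2\Phi=e,\qquad\pt\px\Phi=\pt\phi\,\px\phi,\qquad\pt^2\Phi=e-2W(\phi).
\]
For $|c|\le1$, the function $q_c=(\pt+c\px)^2\Phi$ can be written in two ways:
\begin{align}
q_c&=\tfrac14\sum_\pm(1\mp c)^2(\pt\phi\mp\px\phi)^2-(1-c^2)W(\phi)\label{eq:q1}\\
&=(\px\phi+c\pt\phi)^2+(1-c^2)\bigl(\tfrac12(\pt\phi)^2-\tfrac12(\px\phi)^2-W(\phi)\bigr).\label{eq:q2}
\end{align}

\begin{lemma}\label{lem:convex}
Let $\phi$ be any solution satisfying \eqref{eq:orbital}. Let $p\in\R^2$, $|c|\le1$ and $\ell(s)=p+s(1,c)$. Then for $0\le s\le T$,
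\[
\Phi(\ell(s))\le(1-\tfrac sT)\Phi(\ell(0))+\tfrac sT\Phi(\ell(T))+CT^{3/4}.
\]
\end{lemma}

\begin{proof}
Since $\Phi$ is Lipschitz, we may assume that $T$ is large. Put $\eps=T^{-3/4}$ and $h=\eps^{-1/3}$. A superscript $h$ denotes convolution with a standard mollifier supported in $[-h,h]^2$. Let $l(s)$ be the affine interpolant in the statement. The function
\[
\Phi^h\bigl(\ell(s)+(0,z)\bigr)-l(s)-\eps z^2-C_1\eps^{5/3}s(T-s)
\]
attains its maximum on $[0,T]\times\R$. Suppose that this happens with $0<s<T$, at the space-time point $(t_*,x_*)$. Then $q_c^h(t_*,x_*)\le-2C_1\eps^{5/3}$.

Taking the second difference in $z$ with step $8h$ gives $\int_{|x-x_*|\le4h}e^h(t_*,x)\ud x\lesssim\eps h$. So at some time within $h$ of $t_*$, the energy in $|x-x_*|\le3h$ is $O(\eps h)$. By the local energy inequality, the energy in $|x-x_*|\le h$ is $O(\eps h)$ at all these times. As $\eps h$ is small, there is a vacuum $\zeta$ such that $u=\phi-\zeta$ satisfies $u^2\lesssim\eps h$ on this square, and the mean of $u^2$ over the square is $O(\eps)$. By (H1), the last bracket in \eqref{eq:q2} equals
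\[
\tfrac14(\pt^2-\px^2)(u^2)+\tfrac12uW'(\phi)-W(\phi)=\tfrac14(\pt^2-\px^2)(u^2)+O(u^4).
\]
Hence $q_c^h(t_*,x_*)\ge-C(\eps h^{-2}+\eps^2h)=-2C\eps^{5/3}$, which is a contradiction if $C_1>C$.

The maximum is therefore attained with $s\in\{0,T\}$, and it is $O(h+\eps^{-1})$. Taking $z=0$ yields $\Phi(\ell(s))-l(s)\le C(h+\eps^{-1}+\eps^{5/3}T^2)\le CT^{3/4}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:velocity}]
Lemma~\ref{lem:convex} gives $\Phi(t,ct)/t\le\Phi(t',ct')/t'+Ct^{-1/4}$ for $0<t\le t'\le2t$, and then for all $t'\ge t$ by dyadic summation. Thus $\Phi(t,ct)/t$ converges as $t\to\infty$. The convergence is uniform in $|c|\le1$ because $\Phi$ is Lipschitz. Differentiating twice in $c$, we see that the measures $t\,e(t,ct)\ud c$ converge weakly on $(-1,1)$. By \eqref{eq:orbital}, every limit point of $y(t)/t$ is an atom of the limit measure. The set of limit points is connected, so it is a single point $v=O(\delta)$.

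Define
\[
E_T(p,c)=\frac1T\sum_\pm\bigl(\Phi(p\pm T(1,c))-\Phi(p)\bigr)=\int_{-T}^T\Bigl(1-\frac{|s|}T\Bigr)q_c(p+s(1,c))\ud s .
\]
By Lemma~\ref{lem:convex}, $-CT^{-1/4}\le E_T\le E_{2T}+CT^{-1/4}$. Let $p_n=(t_n,y(t_n))$. The line through $p_n$ with velocity $y(t_n)/t_n$ passes through the origin. Hence $E_{T'}(p_n,y(t_n)/t_n)\to0$ uniformly for $T'\in[t_n/4,t_n/2]$. Dyadic summation and the Lipschitz bound give, for each fixed $T$,
\[
\limsup_nE_T(p_n,v)\le CT^{-1/4}.
\]

Put $r_n^\pm=(\pt\mp\px)(\phi_n-\psi)(0,\cdot)$, which tends weakly to zero. By \eqref{eq:null} and \eqref{eq:q1},
\[
E_T(p_n,v)=E_T^\psi(0,v)+\frac14\sum_\pm(1\mp v)^2\int_{-T}^T\Bigl(1-\frac{|s|}T\Bigr)\bigl|r_n^\pm((v\mp1)s)\bigr|^2\ud s+o(1),
\]
where $E_T^\psi$ is the same quantity for $\psi$. Lemma~\ref{lem:convex} also gives $E_T^\psi\ge-CT^{-1/4}$. Letting $T\to\infty$, we obtain $r_n^\pm\to0$ in $L^2_{\rm loc}$ and $E_T^\psi(0,v)\to0$. For a kink of velocity $c$ one has $q_v=(v-c)^2e$, so $E_T^\psi(0,v)$ tends to $|v-c|$ times its energy. Hence $c=v$.
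\end{proof}

\subsection{The Lax connection and the Jost solution}

We work to the right of the kink. The left side is handled by the reflection $\phi(t,x)\mapsto-\phi(t,-x)$. When treating one side we may multiply $\phi$ by a constant, so we take $b_+=1$.

Fix $R_0$ large and let $\delta$ be small. In the region $x\ge y(t)+R_0$, the function $u=\phi-\zeta_+$ solves $(\pt^2-\px^2)u+\sin u=0$, and
\[
\mathcal E(t,x):=\|(u,\pt u)(t)\|_{(H^1\times L^2)(x,\infty)}\lesssim\delta+e^{-(x-y(t))}.
\]
For $\lambda\in\C\setminus\{0\}$ set
\[
\Omega=\tfrac12(\lambda+\lambda^{-1}),\qquad\xi=\tfrac12(\lambda-\lambda^{-1}),\qquad\theta(t,x)=\tfrac12(\xi x-\Omega t),
\]
and introduce the classical Lax pair \cite{FT}
\begin{align*}
\cX&=\tfrac i2\bigl(\xi\cos\tfrac u2\,\sigma_3+\Omega\sin\tfrac u2\,\sigma_1-\tfrac12\pt u\,\sigma_2\bigr),\\
\cT&=-\tfrac i2\bigl(\Omega\cos\tfrac u2\,\sigma_3+\xi\sin\tfrac u2\,\sigma_1+\tfrac12\px u\,\sigma_2\bigr).
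\end{align*}
The sine-Gordon equation is the compatibility condition for $\px\Psi=\cX\Psi$, $\pt\Psi=\cT\Psi$. Let $M(p',p)$ be the transfer matrix of this system from the point $p$ to the point $p'$. It is holomorphic in $\lambda\neq0$, has determinant one, and is unitary for real $\lambda$. A boost leaves the form $\cX\ud x+\cT\ud t$ unchanged if $\lambda$ is multiplied by the corresponding Doppler factor.

\begin{lemma}\label{lem:jost}
For $\Im\lambda>0$ there is a nowhere vanishing vector $J(p,\lambda)$, holomorphic in $\lambda$, such that $e^{i\theta}J$ solves the Lax system and:
\begin{itemize}
\item[(a)] $|J|\le1$;
\item[(b)] $|J(p,i\tau)|\ge\frac12$ for all $\tau>0$;
\item[(c)] for $\lambda$ in a compact subset of the upper half-plane, $|J(p,\lambda)-(1,0)^\top|\le\frac12$ whenever $\mathcal E(p)$ is sufficiently small.
\end{itemize}
\end{lemma}

\begin{proof}
We have $\Im\xi>|\Im\Omega|$. Fix $t$, put $m=\frac{i\xi}2(\cos\frac u2-1)$, and consider
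\[
J_1(x)=1-\int_x^\infty(mJ_1+\cX_{12}J_2)\ud x',\qquad
J_2(x)=-\int_x^\infty e^{i\xi(x'-x)}(\cX_{21}J_1-mJ_2)\ud x' .
\]
Here $m\in L^1\cap L^\infty$ and $\cX_{12},\cX_{21}\in L^2$. On a half-line where $\mathcal E$ is small, this is a contraction in $L^\infty\times L^2$. We extend the solution to smaller $x$ by the differential equation. This gives (c) and $J\to(1,0)^\top$ as $x\to\infty$. The decaying solution of $\px\Psi=\cX\Psi$ is unique up to a factor, and $M((t',x),(t,x))\to e^{-i\Omega(t'-t)\sigma_3/2}$ as $x\to\infty$ by \eqref{eq:null}. Hence $e^{i\theta}J$ also solves the $t$-equation. The Hermitian part of $\cX$ has norm at most $\frac12\Im\xi$, so $|J|$ is nondecreasing in $x$. This proves (a).

For $\lambda=i\tau$ the vector $J$ is real. Writing $J=|J|(\cos\frac\vartheta2,\sin\frac\vartheta2)^\top$ with $\vartheta(+\infty)=0$, we find
\begin{align*}
\px\vartheta&=\tfrac\tau2\sin(\vartheta-\tfrac u2)+\tfrac1{2\tau}\sin(\vartheta+\tfrac u2)+\tfrac12\pt u,\\
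\px\log|J|&=\tfrac\tau4\bigl(1-\cos(\vartheta-\tfrac u2)\bigr)+\tfrac1{4\tau}\bigl(1-\cos(\vartheta+\tfrac u2)\bigr).
\end{align*}
Let $\tau\ge1$, $\alpha=\vartheta-\frac u2$ and $b=\frac12(\tau+\tau^{-1})$. Then $\px\alpha=b\sin\alpha+f$ with $\|f\|_{L^2}\lesssim\mathcal E$. Multiplying by $\sin\alpha$ and integrating gives
\[
1-\cos\alpha(x)+\frac b2\int_x^\infty\sin^2\alpha\ud x'\lesssim\frac{\mathcal E^2}b .
\]
Thus $\alpha$ stays small and $\|\alpha\|_{L^2}\lesssim\mathcal E/\tau$. It follows that $-\log|J|\lesssim\mathcal E^2$. For $\tau\le1$ use $\alpha=\vartheta+\frac u2$ instead. This proves (b).
\end{proof}

The same constructions apply to limit solutions.

\section{Limit solutions are reflectionless}\label{sec:refl}

\begin{proposition}\label{prop:refl}
Let $\eta\in(0,1)$ and let $\delta$ be sufficiently small depending on $\eta$. Let $\psi$ be a limit solution, and let $\Delta$ be one of the discs
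\[
\Delta_\infty=\{|\lambda|\ge1+\eta\}\cup\{\infty\},\qquad\Delta_0=\{|\lambda|\le(1+\eta)^{-1}\}.
\]
Then there are rank-one projections $P(t,x,\lambda)$, defined for $x>y_\psi(t)+R_0$ and holomorphic in $\lambda\in\Delta$, such that
\[
\px P=[\cX,P],\qquad\pt P=[\cT,P]
\]
for the Lax pair of $\psi$. If $x\le y_\psi(t)+R$, then $\|P\|\le C(\eta,R)$, with a constant independent of the solution.
\end{proposition}

Let $r=(1+\eta)^{1/4}$, and let $p_t=(t,y(t)+R_0)$. We treat both discs together, with the notation
\[
\begin{array}{lll}
\cD=\{\Im\lambda>0,\ |\lambda|>r^3\},&\beta(p)=e^{-i(\theta(p)-\theta(p_0))}&\text{for }\Delta_\infty,\\[2pt]
\cD=\{\Im\lambda>0,\ |\lambda|<r^{-3}\},&\beta(p)=e^{i(\theta(p)-\theta(p_0))}&\text{for }\Delta_0 .
\end{array}
\]
We call $\infty$, respectively $0$, the center of the half-disc $\cD$. The normalized transfer matrix of $\phi$ is
\[
G(p',p)=\frac{\beta(p')}{\beta(p)}M(p',p).
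\]
Constants in this section may depend on $\eta$.

\subsection{A uniform bound on the transfer matrix}

Consider a timelike path with velocity $c(t)$, and let $\Im\lambda>0$. Put
\[
\alpha_1=\tfrac14(1-c)\Im\lambda,\qquad\alpha_2=\tfrac14(1+c)|\lambda|^{-2}\Im\lambda .
\]
Along the path, $\frac{\mathrm d}{\mathrm dt}\Im\theta=\alpha_2-\alpha_1$, and the Hermitian part of $\cT+c\cX$ has norm at most $\alpha_1+\alpha_2$. This has two consequences, valid for $|\lambda|\ge r$ in the case of $\Delta_\infty$ and for $|\lambda|\le r^{-1}$ in the case of $\Delta_0$. First, if a future-directed timelike path of duration $s$ joins $p$ to $p'$, then
\begin{equation}\label{eq:short}
\|G(p',p)\|\le e^{s}.
\end{equation}
Second, since $|y'|\lesssim\delta$, there is $c_0>0$ with
\begin{equation}\label{eq:beta}
|\beta(p_{t'})/\beta(p_t)|\le e^{-c_0(t'-t)\Im\lambda},\qquad t\le t' .
\end{equation}

\begin{lemma}\label{lem:bound}
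We have $\|G(p_{t'},p_t)\|\le C$ on $\cD$, uniformly in $t\le t'$.
\end{lemma}

\begin{proof}
By \eqref{eq:short} it suffices to consider integer times $m<n$. Write $G=G(p_n,p_m)$, $J_j=J(p_j)$ and $\beta_j=\beta(p_j)$. We first work in the upper half of the annulus $r\le|\lambda|^{\pm1}\le r^5$, where the upper sign refers to $\Delta_\infty$ and the lower sign to $\Delta_0$.

Complete $J_j/|J_j|$ to a unitary frame of determinant one. In these frames, $M(p_{j+1},p_j)$ is upper triangular with a bounded off-diagonal entry $b_j$. The matrix $M(p_k,p_j)$ has diagonal entries $D_{kj}$ and $D_{kj}^{-1}$, where
\[
|D_{kj}|=|\beta_k/\beta_j|^{\mp1}\,|J_k|/|J_j| .
\]
The off-diagonal entry of $M(p_n,p_m)$ is $\sum_{m\le j<n}D_{n,j+1}b_jD_{jm}^{-1}$. After multiplication by $\beta_n/\beta_m$, its $j$th term is bounded by $C|J_j|^{-1}|J_{j+1}|^{-1}$ times $|\beta_j/\beta_m|^2$ in the first case, and times $|\beta_n/\beta_{j+1}|^2$ in the second. Put $g_j=-\log|J_j|\ge0$ and $d_j=\min(j-m,n-j)$. By \eqref{eq:beta},
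\[
\|G\|\lesssim\sum_{j=m}^n\exp(2g_j-2c_0d_j\Im\lambda).
\]
Since $(2g-s)_+\le8g^3/s^2$ for $s>0$, it follows that
\begin{equation}\label{eq:logG}
\log\|G\|\le\log\frac C{\Im\lambda}+2g_m+2g_n+C\sum_{m<j<n}\frac{g_j^3}{(d_j\Im\lambda)^2}.
\end{equation}

Let $r^2\le|\lambda_0|^{\pm1}\le r^4$ and $\tau=\Im\lambda_0>0$. Let $D$ be the disc about $\lambda_0$ of radius $c_1\tau$, with $c_1$ small. Each $g_j$ is nonnegative and superharmonic in the upper half-plane, and $g_j(i)\le\log2$ by Lemma~\ref{lem:jost}. The Green function of the half-plane with pole $\lambda_0$ is bounded on $\partial D$ and is $\gtrsim\tau$ at $i$. Comparison with it gives $\inf_Dg_j\lesssim\tau^{-1}$. By (F1), the mean of $g_j^3$ over $D$ is $O(\tau^{-3})$. We average \eqref{eq:logG} over $D$ and use that $\log\|G\|$ is subharmonic. This gives
\[
\log\|G(\lambda_0)\|\le C(\Im\lambda_0)^{-5}.
\]

Since $\|G\|=1$ on the real axis, $\log^+\|G\|$ extends by zero to a subharmonic function on the full annulus. By (F2), it is bounded on the circle $|\lambda|^{\pm1}=r^3$, uniformly in $m$ and $n$. For fixed $m$ and $n$, the function $G$ is bounded on $\cD$ by \eqref{eq:short}. The maximum principle finishes the proof.
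\end{proof}

\subsection{Proof of Proposition~\ref{prop:refl}}

Choose integers $N\to\infty$ along which $G(p_N,p_0)$ converges locally uniformly on $\cD$ to a bounded holomorphic matrix $H$. Since $\det G(p_N,p_0)=\beta(p_N)^2$, we have $\det H=0$. For $\Delta_\infty$ we have $G(p_N,p_0)J(p_0)=J(p_N)$, and for $\Delta_0$ we have $\adj G(p_N,p_0)J(p_N)=J(p_0)$. Thus Lemma~\ref{lem:jost}(b) gives
\begin{equation}\label{eq:Hlower}
\|H(i\tau)\|\ge\tfrac12\qquad\text{for } i\tau\in\cD .
\end{equation}

Let $p=(t,x)$ with $R_0\le x-y(t)\le R$ and $t$ large. Set $F(p)=M(p,p_0)$ and
\[
H_p=\beta(p)^{-1}HF(p)^{-1}=\lim_NG(p_N,p).
\]
There is a timelike path from $p_{t-4R}$ through $p$ to $p_{t+4R}$. By \eqref{eq:short} and Lemma~\ref{lem:bound}, both $\beta(p)F(p)$ and $H_p$ are bounded on $\cD$ by $C(R)$. Hence so is
\[
\Pi^Z(p):=F(p)\,ZH\,F(p)^{-1}=\beta(p)F(p)\,Z\,H_p ,
\]
where $Z$ runs over the four matrix units.

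Let $t_n$ be the sequence defining $\psi$. For a point $p$ with $R_0<x-y_\psi(t)<R$, put $p^n=p+(t_n,y(t_n))$. By Proposition~\ref{prop:velocity} and \eqref{eq:null}, the transfer matrices between such translated points converge to those of $\psi$. Passing to a subsequence for one $p$, we conclude that $\Pi^Z(p^n)$ converges on $\cD$ for all $p$. The limits $\Pi_\infty^Z(p)$ are parallel for the connection of $\psi$. They have determinant zero and trace $\tr(ZH)$.

\emph{Boundary values.} We have $|H|^2I=H^*H+\adj(H)\adj(H^*)$ and $HZH=\tr(ZH)H$. For real $\lambda$, the matrix $F$ is unitary and $|\beta|=1$. Therefore, almost everywhere on the real part of $\partial\cD$,
\begin{equation}\label{eq:key}
|H|^2\,\Pi^Z(p)=\tr(ZH)\,H_p^*H_p+\beta(p)^2\adj(H_p)\adj(H^*)\,Z\,H_p .
\end{equation}
We evaluate this at $p^n$. The functions $\beta(p^n)$ are bounded by one on $\cD$ for large $n$ and tend to zero there. So any product of $\beta(p^n)^2$ with two entries of $H_{p^n}$ tends to zero weak-$*$ on the boundary, by (F3). The factor $\adj(H^*)$ does not depend on $n$. Hence the last term in \eqref{eq:key} tends to zero weak-$*$.

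The matrices $H_{p^n}^*H_{p^n}/|H|^2$ are orthogonal projections. Let $Q$ be a weak-$*$ limit point of them. Then $Q=Q^*$, $0\le Q\le I$, and
\[
\Pi_\infty^Z(p)=\tr(ZH)\,Q
\]
almost everywhere on the real part of $\partial\cD$. By boundary uniqueness, there is a meromorphic matrix $P(p)$ on $\cD$ with $\Pi^Z_\infty(p)=\tr(ZH)P(p)$ for all $Z$. It is a parallel rank-one projection, and its real boundary values are $Q$.

\emph{Absence of poles.} Let $\iota$ be the greatest common inner divisor of the entries of $H$. By \eqref{eq:Hlower}, the singular measure of $\iota$ has no atom at the center of $\cD$. The inner factor of $\beta(p^n)$ is a singular function whose measure is concentrated at the center, so it is coprime to $\iota$. Since $\beta^2H_p=H\adj(\beta F)$, we see that $\iota$ divides $H_{p^n}$. It therefore divides $\Pi^Z(p^n)$ and $\Pi_\infty^Z(p)$. The four functions $\tr(ZH)/\iota$ have no common inner divisor. By (F3), the entries of $P(p)$ belong to the Smirnov class.

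\emph{The bound.} On the real part of $\partial\cD$ we have $\|P\|\le1$, and on the semicircle we have $\|P\|\le C(R)/|H|$. By Lemma~\ref{lem:bound} and \eqref{eq:Hlower}, the integral of $\bigl|\log|H|\bigr|$ against harmonic measure at a fixed imaginary point of $\cD$ is at most $C$. The set $\Delta\cap\cD$ is at positive distance from the semicircle. Hence the Poisson majorant gives $\|P\|\le C(R)$ on $\Delta\cap\cD$, and also on a slightly larger half-disc. The real boundary values are Hermitian, so $P(\bar\lambda)=P(\lambda)^*$ defines a bounded holomorphic extension to $\Delta$. \qed

\section{Rigidity of limit solutions}\label{sec:rigid}

\begin{proposition}\label{prop:rigid}
If $\delta$ is sufficiently small, then every limit solution is a moving kink.
\end{proposition}

The proof is by contradiction and occupies this section.

\subsection{Normalization}

Let $\psi$ be a limit solution, and let $B_t\subset\R^2$ be the disc of radius $4$ about $(t,y_\psi(t))$. Define
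\[
d(t)=\min\bigl\{\|\psi-K_{c,a}\|_{H^1(B_t)}:|c|\le\tfrac12,\ |ct+a-y_\psi(t)|\le1\bigr\},\qquad A=\sup_{t\in\R}d(t)\lesssim\delta .
\]
For two kinks in this compact family, the $H^1$ distance on a unit disc in $B_t$ is comparable to the distance between their velocities and their positions at time $t$. Thus a minimizer has $|c|+|ct+a-y_\psi(t)|\lesssim\delta$. Also, minimizers at times that differ by at most one have velocities and positions, at a common time, that differ by $O(A)$. If $A=0$, then $\psi$ equals a single kink near its world line, and hence everywhere by the sideways energy estimate.

Suppose that Proposition~\ref{prop:rigid} is false. Then there are limit solutions $\psi_n$, coming from data of size $\delta_n\to0$, with $A_n>0$. Choose a time at which $d\ge A_n/2$. Apply a translation and a boost of velocity $O(\delta_n)$ that map the minimizer at this time to $K$, and its center at this time to the origin. We keep the name $\psi_n$ for the transformed solution, and we set
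\[
w_n=A_n^{-1}(\psi_n-K),\qquad T_n=A_n^{-1/3}.
\]
Summing the increments of the minimizers, we find that the $H^1$ norm of $w_n$ on $[t-1,t+1]\times[-1,1]$ is $O(\jt^2)$ for $|t|\le4T_n$. For these times the transformed path $y_{\psi_n}$ stays in $|x|\le1$. By Fubini's theorem and the sideways energy estimate, for each $R$ and large $n$,
\begin{equation}\label{eq:wn}
|w_n(t,x)|+\|\nabla w_n(\cdot,x)\|_{L^2(t-1,t+1)}\le C(R)\jt^2,\qquad|x|\le R,\quad|t|\le3T_n .
\end{equation}
Moreover,
\begin{equation}\label{eq:wneq}
(\pt^2+L)w_n=-\tfrac12A_nW'''(K)w_n^2+O(A_n^2|w_n|^3).
\end{equation}
Along a subsequence, $w_n$ converges locally uniformly to a real solution $w$ of $(\pt^2+L)w=0$, which satisfies \eqref{eq:wn} for all $t$. For each $x$, the derivatives converge weakly in $L^2_{\rm loc}(\mathrm dt)$.

\subsection{The Riccati equation}

If $\Psi$ solves the Lax system, then $\rho=\Psi_2/\Psi_1$ satisfies
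\begin{equation}\label{eq:ric}
\pt\rho=\cR(u,\px u,\rho):=i\Omega\cos\tfrac u2\,\rho-\tfrac{i\xi}2\sin\tfrac u2\,(1-\rho^2)+\tfrac14\px u\,(1+\rho^2).
\end{equation}
The tail $\kappa=K-\zeta_+=O(e^{-x})$ of the kink satisfies $\kappa'=-2\sin\frac\kappa2$ for large $x$. Put
\[
\rho_K=\frac{\lambda-i}{\lambda+i}\tan\frac\kappa4 .
\]
A direct computation shows that $(1,\rho_K)^\top$ is an eigenvector of the Lax matrix $\cT_K$ of the kink, with eigenvalue $-i\Omega/2$, and that
\begin{equation}\label{eq:ricK}
\cR(\kappa,\kappa',\rho_K+\sigma)=i\Omega\sigma+q\sigma^2,\qquad q=\tfrac{i\xi}2\sin\tfrac\kappa2+\tfrac14\kappa' .
\end{equation}

Fix a small $\eta>0$. In addition to $\Delta_\infty$ and $\Delta_0$, we use the following compact subset of the upper half-plane:
\[
\Delta_i=\bigl\{\Omega+i\sqrt{1-\Omega^2}:\ \Omega\in\C,\ |\Omega|\le1-\eta\bigr\}.
\]
Let $\Delta$ be any of these three sets. We fix $x\ge x_\eta$, with $x_\eta$ sufficiently large, and then take $n$ large.

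\begin{lemma}\label{lem:rho}
For $u=\psi_n-\zeta_+$, equation \eqref{eq:ric} has a solution $\rho_n(t,\lambda)$ on $|t|\le2T_n$ that is holomorphic in $\lambda\in\Delta$ and satisfies $|\rho_n|\le1$. The function $\mu_n=A_n^{-1}(\rho_n-\rho_K)$ satisfies
\begin{equation}\label{eq:mu}
|\mu_n(t,\lambda)|\le C\jt^2,\qquad|t|\le T_n,
\end{equation}
locally uniformly in the interior of $\Delta$, with $C$ independent of $n$.
\end{lemma}

\begin{proof}
The boost changes $\lambda$ only by a factor $1+O(\delta_n)$. For $\Delta_i$ we can therefore take $\rho_n=J_2/J_1$, by Lemma~\ref{lem:jost}(c).

For the other two discs, let $P_n$ be given by Proposition~\ref{prop:refl} with $\eta/2$ in place of $\eta$, and put $z=(1,\rho_K)^\top$. Let $|s_n|\le2T_n$. Since $A_nT_n^2\to0$, a subsequence of $P_n(s_n+t,x,\lambda)$ converges to a holomorphic projection that is bounded for $t\in\R$ and solves $\pt P=[\cT_K,P]$. When $\Im\Omega\ne0$, boundedness forces $P$ to commute with $\cT_K$. By analyticity, either $Pz=z$ on all of $\Delta$ or $Pz=0$ on all of $\Delta$. By continuity in $t$, and after replacing $P_n$ by $I-P_n$ if necessary, $P_nz\to z$ uniformly on $[-2T_n,2T_n]\times\Delta$. We take for $\rho_n$ the slope of $P_nz$. It solves \eqref{eq:ric} because the range of $P_n$ is parallel.

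To prove \eqref{eq:mu}, let $\sigma=\rho_n-\rho_K$ and $\lambda\in\partial\Delta$. There $\Omega\ne0$, and $|q\sigma/\Omega|\le\frac12$ because $q=O(e^{-x})$. By \eqref{eq:ricK}, the bounded function $s=\sigma/(1+q\sigma/(i\Omega))$ satisfies
\[
\pt s=i\Omega s+O\bigl(A_n(|w_n|+|\px w_n|)\bigr).
\]
Integrate over a time interval of length $T_n$, in the direction in which the homogeneous solution decays. By \eqref{eq:wn}, for $|t|\le T_n$,
\[
|\sigma(t,\lambda)|\le Ce^{-T_n|\Im\Omega|}+\frac{CA_n\jt^2}{|\Im\Omega|^3}\le\frac{CA_n\jt^2}{|\Im\Omega|^3}.
\]
Let $\varpi$ be $1-(1+\eta)^2\lambda^{-2}$, $1-(1+\eta)^2\lambda^2$, or $(1-\eta)^2-\Omega^2$, for $\Delta_\infty$, $\Delta_0$, or $\Delta_i$ respectively. Then $|\varpi|\le C|\Im\Omega|$ on $\partial\Delta$, and $\varpi$ has no zeros in the interior. The maximum principle applied to $\varpi^3\sigma$ gives \eqref{eq:mu}.
\end{proof}

Taylor expansion of \eqref{eq:ric} now gives, locally uniformly for $\lambda\ne0,\infty$ in the interior of $\Delta$,
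\begin{equation}\label{eq:expand}
(\pt-i\Omega)\mu_n=a_0w_n+a_1\px w_n+A_n\cQ(w_n,\px w_n,\mu_n)+O\bigl(A_n^2\jt^6(1+|\px w_n|)\bigr).
\end{equation}
All terms are holomorphic in $\lambda$, and
\begin{equation}\label{eq:coeff}
a_0=-\tfrac{i\xi}4+O(e^{-2x}),\qquad a_1=\tfrac14+O(e^{-2x}).
\end{equation}
The quadratic form $\cQ$ contains no term $(\px w_n)^2$. Its coefficients are $O(e^{-x})$, because $\cR$ is an odd function of $(u,\px u,\rho)$.

By \eqref{eq:expand}, the $\mu_n$ are equicontinuous in $t$. This extends to $\lambda=0,\infty$ by the maximum principle. Along a subsequence, $\mu_n$ therefore converges locally uniformly to a function $\mu$ with
\begin{equation}\label{eq:mulin}
(\pt-i\Omega)\mu=a_0w+a_1\px w .
\end{equation}

\begin{lemma}\label{lem:nontrivial}
The function $w$ is not of the form $(\alpha+\alpha't)K'$ with constants $\alpha,\alpha'$.
\end{lemma}

\begin{proof}
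On $\Delta_\infty$, insert $\rho_n=\rho^{(0)}+\rho^{(1)}\lambda^{-1}+\cdots$ into \eqref{eq:ric}. Since $|\rho_n|\le1$, the terms of order $\lambda$ and of order $1$ give
\[
\rho^{(0)}=\tan\frac u4,\qquad(\pt-\px)u=\frac{2i\rho^{(1)}}{1+(\rho^{(0)})^2}.
\]
The same formulas hold for $\rho_K$ and $\kappa$. So the convergence of $\mu_n$ implies that $(\pt-\px)w_n(\cdot,x)$ converges locally uniformly. The expansion at $\lambda=0$ gives the same for $(\pt+\px)w_n(\cdot,x)$. By the sideways energy estimate, $w_n\to w$ strongly in $H^1_{\rm loc}(\R^2)$.

If $w=(\alpha+\alpha't)K'$, then $\psi_n-K_{-A_n\alpha',-A_n\alpha}=o(A_n)$ in $H^1_{\rm loc}$. This contradicts our choice of a time with $d\ge A_n/2$.
\end{proof}

\subsection{The linear limit}

Let $I\subset\R\setminus\{\pm1\}$ be a compact interval, and choose $\eta$ small. If $I\subset(-1,1)$, we have the branch $\lambda(\Omega)\in\Delta_i$ on $I$, for which $\xi=i\sqrt{1-\Omega^2}$. If $I$ lies outside $[-1,1]$, we have two branches, one in $\Delta_\infty$ and one in $\Delta_0$, with opposite nonzero values of $\xi$.

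Fix a smooth cutoff $\gamma$ supported in $(-1,1)$ and equal to one near zero, and put $\gamma_n(t)=\gamma(t/T_n)$. For $\chi\in C_c^\infty(I)$ and each branch, define
\[
\Lambda_n^\chi[f]=\int_\R\gamma_n(t)\int_I\chi(\Omega)e^{-i\Omega t}f(t,\lambda(\Omega))\ud\Omega\ud t .
\]
If $f$ is holomorphic in $\lambda$ near $\lambda(I)$ and bounded there by $h(t)$, then for every $N$ the inner integral is $O(\|\chi\|_{C^N}\jt^{-N}h(t))$. Since $e^{-i\Omega t}(\pt-i\Omega)\mu_n=\pt(e^{-i\Omega t}\mu_n)$, an integration by parts in $t$ shows that $\Lambda_n^\chi[(\pt-i\Omega)\mu_n]$ is smaller than any power of $A_n$. Thus \eqref{eq:expand} yields
\begin{equation}\label{eq:onshell}
\Lambda_n^\chi[a_0w_n+a_1\px w_n]=-A_n\Lambda_n^\chi[\cQ(w_n,\px w_n,\mu_n)]+O(A_n^2).
\end{equation}

\begin{lemma}\label{lem:linear}
The function $w$ is a finite sum of terms $t^je^{i\Omega t}f_{\Omega,j}(x)$ with $j\le2$, where $\Omega=\pm1$ or $\Omega^2$ is an eigenvalue of $L$. The coefficients and their derivatives decay exponentially if $|\Omega|<1$, and grow at most polynomially if $|\Omega|=1$. Some term with $\Omega>0$ is nonzero.
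\end{lemma}

\begin{proof}
Let $\widehat w(\Omega,x)=\int e^{-i\Omega t}w\ud t$, a tempered distribution in $\Omega$ that solves $(L-\Omega^2)\widehat w=0$. Letting $n\to\infty$ in \eqref{eq:onshell} gives $a_0\widehat w+a_1\px\widehat w=0$ in the interior of $I$, for each branch and all $x\ge x_\eta$.

If $I$ lies outside $[-1,1]$, the two relations are independent by \eqref{eq:coeff}. So $\widehat w$ is supported in $[-1,1]$.

If $I\subset(-1,1)$, the relation reads
\[
\px\widehat w=-\bigl(\sqrt{1-\Omega^2}+O(e^{-2x})\bigr)\widehat w,
\]
with an error that is holomorphic in $\Omega$. Hence $\widehat w$ and $\px\widehat w$ decay exponentially as $x\to\infty$, as distributions in the interior of $I$. The same holds as $x\to-\infty$, by the argument on the left of the kink. Let $f_\pm(x,\Omega)$ be the Jost solutions of $Lf=\Omega^2f$ that decay at $\pm\infty$. The Wronskians of $\widehat w$ with $f_+$ and $f_-$ are independent of $x$, so they vanish. Thus $\widehat w=0$ wherever $f_+$ and $f_-$ are linearly independent.

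We have shown that $\widehat w$ is supported on the stated finite set. This gives the form of $w$, with $j\le2$ by \eqref{eq:wn}, and the exponential decay. For $\Omega=\pm1$, the function $(L-1)f_{\Omega,j}$ is a linear combination of the $f_{\Omega,j'}$ with $j'>j$. Polynomial growth follows by descending induction on $j$.

Finally, suppose that only $\Omega=0$ occurs. Then $f_{0,2}$ and $f_{0,1}$ are multiples of $K'$, and $Lf_{0,0}=-2f_{0,2}$. Pairing with $K'$ gives $f_{0,2}=0$, so $f_{0,0}$ is also a multiple of $K'$. This contradicts Lemma~\ref{lem:nontrivial}. As $w$ is real, a positive frequency occurs.
\end{proof}

\subsection{The second harmonic}

We write $\widehat\chi(t)=\int\chi(\Omega)e^{-i\Omega t}\ud\Omega$. The next lemma says that $\psi_n$ carries no radiation of size $A_n^2$.

\begin{lemma}\label{lem:second}
Let $I\subset(1,\infty)$ be a compact interval. For all sufficiently large $|x|$ and all $\chi_0,\chi_1\in C_c^\infty(I)$,
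\[
\limsup_{n\to\infty}\frac1{A_n}\biggl|\int_\R\gamma_n\bigl(\widehat\chi_0\,w_n+\widehat\chi_1\,\px w_n\bigr)(t,x)\ud t\biggr|\le Ce^{-|x|/2}\bigl(\|\chi_0\|_{C^6}+\|\chi_1\|_{C^6}\bigr),
\]
with $C$ independent of $x$.
\end{lemma}

\begin{proof}
Let $x>0$. By \eqref{eq:coeff}, the matrix formed by the pairs $(a_0,a_1)$ on the two branches has a holomorphic inverse near $I$, bounded uniformly in $x$. The integral is therefore a sum, over the two branches, of terms $\Lambda_n^\chi[a_0w_n+a_1\px w_n]$ with $\|\chi\|_{C^6}\lesssim\|\chi_0\|_{C^6}+\|\chi_1\|_{C^6}$.

We apply \eqref{eq:onshell} along a subsequence that realizes the upper limit and on which the $\mu_n$ converge. We may pass to the limit in the quadratic term by \eqref{eq:wn} and \eqref{eq:mu}. It remains to show that, near $\lambda(I)$,
\[
|\cQ(w,\px w,\mu)|\le Ce^{-x/2}\jt^4 .
\]
By Lemma~\ref{lem:linear}, $|w|+|\px w|\le Cx^N\jt^2$ for some $N$. Since $\mu$ grows at most polynomially in $t$, we may integrate \eqref{eq:mulin} from $t=\pm\infty$. This gives $|\mu|\le Cx^N\jt^2|\Im\Omega|^{-3}$ on the boundary of a slightly smaller disc. As in Lemma~\ref{lem:rho}, the maximum principle gives $|\mu|\le Cx^N\jt^2$ near $\lambda(I)$, with $C$ independent of $x$. The coefficients of $\cQ$ are $O(e^{-x})$, and the claim follows.
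\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rigid}]
Let $\nu\in(0,1]$ be the largest frequency in $w$, and let $t^je^{i\nu t}f(x)$ be the nonzero term of highest degree at this frequency. Then $Lf=\nu^2f$, and $f\in L^2$ if $\nu<1$. By (H2), $2\nu>1$.

Let $g$ be the solution of $Lg=4\nu^2g$ provided by (H3). Let $g(x,\Omega)$ solve $Lg=\Omega^2g$ with the same Cauchy data at $x=0$. Choose a compact interval $I\subset(1,\infty)$ around $2\nu$ that contains no other frequency of $w^2$. Choose $\chi\in C_c^\infty(I)$ equal to $(\Omega-2\nu)^{2j}$ near $2\nu$, and put
\[
Y(t,x)=\int_I\chi(\Omega)e^{-i\Omega t}g(x,\Omega)\ud\Omega .
\]
Then $(\pt^2+L)Y=0$, and $Y$ is a Schwartz function of $t$. Every $\Omega$-derivative of $g$ and of $\px g$ grows at most polynomially in $x$.

Multiply \eqref{eq:wneq} by $\gamma_nY$ and integrate over $\R\times[-R,R]$. Terms in which a derivative falls on $\gamma_n$ are smaller than any power of $A_n$. We obtain
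\[
\int_\R\gamma_n\Bigl[Y\px w_n-w_n\px Y\Bigr]_{x=-R}^{x=R}\ud t=\frac{A_n}2\int_{-R}^R\int_\R\gamma_nW'''(K)w_n^2Y\ud t\ud x+O(A_n^2).
\]
Divide by $A_n$ and let $n\to\infty$. By Lemma~\ref{lem:second}, the left side contributes $O(R^Ne^{-R/2})$ for some $N$. Letting $R\to\infty$ gives
\[
\int_\R W'''(K)\int_\R w^2Y\ud t\ud x=0 .
\]
Only the frequency $2\nu$ of $w^2$ contributes. Its coefficient is a polynomial in $t$ with leading term $t^{2j}f^2$. Since $\chi$ vanishes to order exactly $2j$ at $2\nu$, the inner integral is a nonzero constant multiple of $f^2g$. This contradicts (H3).
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:example}}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:main}}

By Propositions~\ref{prop:velocity} and~\ref{prop:rigid}, every limit solution has the form $K_{v,a}$, with the same $v$. The function $a\mapsto\int K_{v,a}(0,x)K'(x)\ud x$ is strictly decreasing, so \eqref{eq:orth} determines $a$ as well. Thus there is only one limit solution. By Proposition~\ref{prop:velocity}, $(\phi,\pt\phi)(t,y(t)+\cdot)$ converges to its Cauchy data in $H^1_{\rm loc}\times L^2_{\rm loc}$ as $t\to\infty$. Differentiating \eqref{eq:orth} gives
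\[
y'(t)=-\frac{\int\pt\phi(t,y(t)+x)K'(x)\ud x}{\int\px\phi(t,y(t)+x)K'(x)\ud x}\longrightarrow v .
\]
Replacing $y$ by $y+a$ finishes the proof. \qed

\subsection{Proof of Theorem~\ref{thm:example}}

\emph{Step 1: the coupling constants of the $\phi^4$ model.} Let $W_0=\frac18(1-\phi^2)^2$ and $s=x/2$. Then $K=\tanh s$, $W_0'''(K)=3K$, and $4L=-\partial_s^2+4-6\sech^2s$. The internal mode is $\frac34$, with eigenfunction $K\sech s$. It satisfies the Fermi golden rule; see \cite{KM1} and \cite[Section~1.4]{CLY}. The solutions of $Lf=f$ are spanned by
\[
f_e=3K^2-1,\qquad f_o=sf_e-3K .
\]
The solutions of $Lg=4g$ are spanned by the even and odd parts $g_e,g_o$ of
\[
g=e^{iks}(3K^2-3ikK-1-k^2),\qquad k=2\sqrt3 .
\]
We claim that the three integrals
\begin{equation}\label{eq:three}
\int Kf_e^2\,g\ud s,\qquad\int Kf_ef_o\,g\ud s,\qquad\int Kf_o^2\,g\ud s,
\end{equation}
taken in the Abel sense, are nonzero. For a polynomial $h$ and real $\omega\ne0$, shifting the contour by $i\pi$ gives
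\begin{equation}\label{eq:residue}
\int_\R h(\tanh s)e^{i\omega s}\ud s=\frac{\pi i}{\sinh(\pi\omega/2)}\Res_{z=0}\bigl(h(\coth z)e^{i\omega z}\bigr).
\end{equation}
The even part of $e^{ikz}(3\coth^2z-3ik\coth z-1-k^2)$ is
\[
3z^{-2}\bigl(1+\tfrac73z^2+\tfrac{121}{15}z^4-\tfrac{3530}{189}z^6+\cdots\bigr),
\]
while
\[
\coth z\,(3\coth^2z-1)^2=9z^{-5}\bigl(1+z^2+\tfrac49z^4+\tfrac{29}{315}z^6+\cdots\bigr).
\]
The residue of the product is $-256$. So the first integral in \eqref{eq:three} equals $-256\pi i/\sinh(\sqrt3\pi)$.

The other two are computed from \eqref{eq:residue}, since multiplication by $s$ corresponds to $-i\partial_\omega$. The residues are polynomials in $\omega$ with algebraic coefficients. Put $c=\coth(\sqrt3\pi)$. After division by the first integral, the second and third have the form
\[
\tfrac i2\pi c+\alpha_1,\qquad-\tfrac14\pi^2(2c^2-1)+\alpha_2\pi c+\alpha_3,
\]
with algebraic numbers $\alpha_j$. Neither vanishes, because $\pi$ and $e^{\sqrt3\pi}$ are algebraically independent \cite{Nes}. This proves the claim.

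\emph{Step 2: the modified potentials.} Let $B\ge0$ be a nonzero even smooth function, supported in $\{1-\eps'<|\phi|<1\}$ with $\eps'<\eps$ small. Let $\Theta$ be smooth, with values in $[0,1]$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For large $N$ and small $|\tau|$, define an even potential by
\[
W_{N,\tau}=W_0+\tau B+\Bigl(1-\Theta\Bigl(\frac{-\log|u|}N\Bigr)\Bigr)(1-\cos u-W_0),\qquad u=|\phi|-1 .
\]
Put $W_{\infty,\tau}=W_0+\tau B$. Each $W_{N,\tau}$ satisfies (H1), and $W_{N,\tau}-W_{\infty,\tau}=O(e^{-N})$ in $C^2$.

We take the kinks odd. We define $f_e,f_o,g_e,g_o$ for these potentials by the same Cauchy data at $x=0$ as for $W_0$. Uniformly in $N$ and $\tau$, for $x\ge0$,
\[
1-K=e^{-(x-x_0)}\bigl(1+O(e^{-x})\bigr),\qquad W''(K)=1+O(e^{-x}),
\]
where $x_0=x_0(N,\tau)$ is bounded. Hence, up to errors $O(e^{-x/2})$, the functions $f_e,f_o$ are affine and $g_e,g_o$ are combinations of $e^{\pm i\sqrt3x}$. The functions themselves, locally uniformly, and their asymptotic coefficients depend continuously on $(1/N,\tau)$, including at $N=\infty$. Since $W_0=\frac12u^2+\frac12u^3+\frac18u^4$, we also have
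\[
W_{N,\tau}'''(K(x))=3\Theta_N(x-x_0)+O(e^{-x}),\qquad\Theta_N=\tfrac16(1-\partial)(2-\partial)(3-\partial)\bigl[\Theta(\cdot/N)\bigr].
\]
The function $\Theta_N$ equals $1$ on $(-\infty,N]$, vanishes on $[2N,\infty)$, and has $j$th derivative $O(N^{-j})$.

Consider the integrals
\[
\Gamma_{ee}=\int W'''(K)f_e^2g_o\ud x,\quad\Gamma_{eo}=\int W'''(K)f_ef_og_e\ud x,\quad\Gamma_{oo}=\int W'''(K)f_o^2g_o\ud x .
\]
We use dominated convergence for the exponentially decaying parts of the integrands, and repeated integration by parts for the terms $x^j\Theta_N(x-x_0)e^{\pm i\sqrt3x}$. It follows that, as $N\to\infty$ and $\tau\to0$, these integrals converge to their Abel values for $W_0$. By parity and Step~1, the limits are nonzero.

For $f=\alpha f_e+\alpha'f_o$, the integrals in (H3) with $g_e$ and $g_o$ are $2\alpha\alpha'\Gamma_{eo}$ and $\alpha^2\Gamma_{ee}+\alpha'^2\Gamma_{oo}$. They vanish together only if $f=0$. So the threshold part of (H3) holds for large $N$ and small $\tau$. The eigenvalue near $\frac34$ persists. So does its Fermi golden rule, by dominated convergence.

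\emph{Step 3: restoring the resonance.} Let $S(N,\tau)=\lim_{x\to\infty}f_e'(x)$. We compute $\partial_\tau S(\infty,0)$. Differentiating $K'^2=2W(K)$ gives $\partial_\tau K=K'\int_0^xB(K)K'^{-2}$. The potential $V=W''(K)$ therefore satisfies
\[
\partial_\tau V=B''(K)+V'\int_0^xB(K)K'^{-2}.
\]
For $W_0$ we have $f_e(\infty)=2$ and $V'>0$ on $(0,\infty)$. A Wronskian identity gives
\[
2\,\partial_\tau S(\infty,0)=\int_0^\infty f_e^2\,\partial_\tau V\ud x\ge\int_0^1B(\phi)\,\partial_\phi^2\Bigl(\frac{2(3\phi^2-1)^2}{1-\phi^2}\Bigr)\ud\phi>0,
\]
because $B$ is supported close to $1$. Thus $S(\infty,\cdot)$ changes sign at $0$. By continuity there are $\tau_N\to0$ with $S(N,\tau_N)=0$.

For $W=W_{N,\tau_N}$, the function $f_e$ is an even threshold resonance. It is uniformly close to $3\tanh^2(x/2)-1$, and locally close in $C^1$, so it has exactly two zeros. By Sturm's oscillation theorem, $L$ has exactly two eigenvalues below $1$. These are $0$ and the eigenvalue near $\frac34$. Hence (H2) and (H3) hold, and $W$ has the stated properties for large $N$. \qed

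\end{document}
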